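\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\ttt}{\mathsf{t}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Liquid States and Anisotropic KPZ Growth\\ in the Stochastic Six Vertex Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
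\maketitle

\begin{abstract}
We construct the liquid phase of the stochastic six vertex model. For all values of the parameters and every slope in the open unit square outside the closed Bukman--Shore lens, we obtain a translation invariant ergodic Gibbs measure whose height variance grows logarithmically. Along paths going north and west, the height fluctuations converge to those of a Gaussian free field with an explicit covariance. We also compute, in these states, the current of the irreversible dynamics of Nicoletti and Petrov. Its Hessian determinant is strictly negative at every liquid slope, which is the defining property of the anisotropic KPZ class.

The states are built from the ground state of the $q$-boson chain by means of the Yang--Baxter equation. The main estimate comes from comparing two sum rules for this chain.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

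\section{Introduction}

\subsection{Overview}

A basic problem about a random surface model is to describe its \emph{pure states}, that is, its translation invariant ergodic Gibbs measures. For dimer models this was done in \cite{KOS}. There a typical slope carries a \emph{liquid} state, in which the variance of the height grows logarithmically with the distance. Several irreversible growth processes preserve dimer states \cite{BF,Ton,CFT}. Their average speed, or \emph{current}, is a function of the slope with negative Hessian determinant. This sign defines the \emph{anisotropic KPZ class}.

For the ferroelectric six vertex model, whose Gibbs measures are those of the stochastic six vertex model \cite[Appendix A.1]{Agg18}, Bukman and Shore \cite{BS} predicted a different phase diagram. The square of slopes contains a lens $\mathfrak H$. There should be no pure states inside the lens, states with KPZ fluctuations on its boundary, and liquid states outside. Aggarwal proved the first two predictions \cite{Agg18,Agg22}. The third remained open, including the existence of the states; see \cite[Section 1.1]{Agg22} and \cite[Section 2.3]{NP}.

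Nicoletti and Petrov \cite{NP} derived a growth process for the six vertex model from the Yang--Baxter equation (a related process on the torus is due to Borodin and Bufetov \cite{BB}). They found its current on the boundary of the lens and conjectured anisotropic KPZ behavior, at least for weights close to those of a dimer model. A formula along one curve of slopes does not determine the Hessian, so the conjecture could not be tested.

The \textbf{main results of this paper} address both problems, for all parameters of the stochastic six vertex model:
\begin{itemize}
\item Every slope in $(0,1)^2\setminus\overline{\mathfrak H}$ carries a pure state. Together with \cite{Agg18,Agg22}, this determines which slopes occur.
\item This state is liquid. Its height fluctuations along northwest paths converge to those of a Gaussian free field.
\item The current in this state is given by an explicit formula, and its Hessian determinant is negative everywhere in the liquid region.
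\end{itemize}

Let us compare with what is known away from the free fermion point. Gaussian free field limits were obtained for weakly interacting dimers in \cite{GMT}. For the six vertex model at zero slope they were obtained in \cite{DKLM,ADHLM}, within the range $-1\le\Delta\le-\frac12$, and in \cite{OAI} for $a=b=1$, $0<c\le2$. The surface tension at general slopes was studied for the five vertex model in \cite{dGKW} and for square ice in \cite{BO}. None of these works treats the six vertex model with $\Delta>1$. In that regime the usual FKG property fails, and the Bethe roots of the transfer matrix lie on a complex curve which is not known explicitly. Gaussian behavior had been predicted from the Bethe ansatz, see \cite{NK}.

We avoid the six vertex transfer matrix. The stochastic six vertex weights intertwine two rows of the $q$-boson model \cite{BBW}. In the spirit of Baxter's $Z$-invariance \cite{Bax}, we regard both the rows and the columns of the six vertex lattice as rows of that model. Its transfer matrices are normal, and all its Bethe momenta are real.

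Our main tool is the spectral measure of the $q$-boson height function (spectral measures are also central in \cite{DKLM}). The $f$-sum rule and the lower edge of the spectrum bound its mass from above at every scale. Slavnov's determinant gives its total mass, which turns out to match the sum of these bounds up to $O(1)$. So the bounds are asymptotically attained at large scales, and this forces Gaussian behavior.

\subsection{Main results}\label{sub:results}

Fix $q,u\in(0,1)$, and put $\delta_1=\frac{q(1-u)}{1-qu}$, $\delta_2=\frac{1-u}{1-qu}$. We list the occupations of the edges at a vertex in the order (bottom, left; top, right). The weights are
\begin{gather*}
w_u(0,0;0,0)=w_u(1,1;1,1)=1,\qquad w_u(1,0;1,0)=\delta_1,\qquad w_u(0,1;0,1)=\delta_2,\\
w_u(1,0;0,1)=1-\delta_1,\qquad w_u(0,1;1,0)=1-\delta_2 .
\end{gather*}
The height function $h$ lives on the faces, which we index by $\Z^2$. It increases by one when an occupied edge is crossed going north or west. We set $h(0)=0$ and $\bar h=h-\E h$. The \emph{slope} $(\sss,\ttt)$ consists of the densities of occupied vertical and horizontal edges. With $\varphi(\sss)=\sss/(\sss+u-\sss u)$, the set $(0,1)^2\setminus\overline{\mathfrak H}$ is the union of
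\[
\mathfrak L=\{(\sss,\ttt)\in(0,1)^2:\ \ttt>\varphi(\sss)\}
\]
and its image under $(\sss,\ttt)\mapsto(1-\sss,1-\ttt)$. Exchanging occupied and empty edges preserves the Gibbs property, swaps these two regions, and reverses the sign of the current. It is therefore enough to treat $\mathfrak L$.

The answers are expressed through one integral equation. For $\theta\in(0,\pi)$, let $Z$ solve
\[
Z(p)-\int_{-\theta}^{\theta}\kappa(p-p')Z(p')\,dp'=1\quad(p\in\R),\qquad \kappa(p)=\frac1{2\pi}\,\frac{1-q^2}{1-2q\cos p+q^2}.
\]
Define
\begin{equation}\label{eq:rho}
K(\theta)=Z(\theta)^2,\qquad
\rho(\xi,\theta)=\frac12+\frac1{4\pi}\int_\theta^{2\pi-\theta}\frac{\sinh\xi}{\cosh\xi-\cos p}\,Z(p)\,dp,
\end{equation}
and for $x>0$ let $\zeta_x=\frac{\pi}{K}(\rho_\xi-\ii\rho_\theta)(\log x,\theta)$. Put $\lambda=-\log u>0$.

\begin{proposition}\label{prop:param}
The map $(\xi,\theta)\mapsto(\sss,\ttt)=(\rho(\xi,\theta),\rho(\xi+\lambda,\theta))$ is a real analytic diffeomorphism from $\R\times(0,\pi)$ onto $\mathfrak L$.
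\end{proposition}

Given a slope in $\mathfrak L$, we set $x=e^\xi$ and $y=x/u$. Define the real linear map $\mathbf z\colon\R^2\to\mathbb C$ by $\mathbf z(-a,b)=a\zeta_x+b\zeta_y$. By Proposition \ref{prop:param} it is invertible.

\begin{theorem}[Liquid states]\label{thm:liquid}
For every $(\sss,\ttt)\in\mathfrak L$ there is a pure state $\mu$ of slope $(\sss,\ttt)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item We have $\Var h(P)\le C\log(2+|P|)$ for all $P\in\Z^2$. For each $P\ne0$ there is $c>0$ such that $n^{-1}\sum_{j=1}^n\Var h(jP)\ge c\log n$ for all large $n$.
\item As $P=(-a,b)\to\infty$ with $a,b\ge0$,
\[
\Var h(P)=\Bigl(\frac{K}{\pi^2}+o(1)\Bigr)\log|P|.
\]
\item For each $L$, let $P_0,\dots,P_L$ be a path of faces with north and west steps. Suppose that $L^{-1}P_{\lfloor L\tau\rfloor}\to\gamma(\tau)$ uniformly on $[0,1]$. For every continuous real $f$ with $\int_0^1f=0$, the variable $\int_0^1f(\tau)\bar h(P_{\lfloor L\tau\rfloor})\,d\tau$ converges in law to the centered Gaussian with variance
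\begin{equation}\label{eq:gff}
-\frac{K}{2\pi^2}\int_0^1\!\!\int_0^1f(\tau)f(\tau')\log\bigl|\mathbf z(\gamma(\tau))-\mathbf z(\gamma(\tau'))\bigr|\,d\tau\,d\tau'.
\end{equation}
\end{enumerate}
\end{theorem}

We now recall the dynamics of \cite{NP}. Two vertically adjacent vertices form an \emph{up seed} in the following three cases.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c}
\text{lower vertex}&\text{upper vertex}&\text{rate}\\\hline
(0,1;0,1)&(0,0;0,0)&\frac{1-q}{(1-u)(1-qu)}\\
(1,0;0,1)&(0,0;0,0)&\frac{q(1-u)}{u(1-q)(1-qu)}\\
(0,1;0,1)&(0,1;1,0)&\frac{1-qu}{u(1-u)(1-q)}
\end{array}
\]
Immediately to the right of the seed there is a maximal run of faces whose lower edge is occupied and whose upper edge is empty. At the indicated rate, the height decreases by one on this run. \emph{Down seeds} are obtained by exchanging occupied and empty edges. They have the same rates and increase the height.

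Let $V^\uparrow$ and $V^\downarrow$ be the total rates of the up and down jumps affecting a fixed face. The \emph{current} of a state is its mean growth rate $J=\E(V^\downarrow-V^\uparrow)$, as in \cite[(7.2)]{NP}.

\begin{theorem}[Current]\label{thm:current}
The state in Theorem \ref{thm:liquid} can be chosen so that $V^\uparrow$ and $V^\downarrow$ are integrable and
\begin{equation}\label{eq:current}
J(\sss,\ttt)=-u^{-1}\rho_\xi(\xi+\lambda,\theta).
\end{equation}
This function is real analytic on $\mathfrak L$, and $\det\operatorname{Hess}J(\sss,\ttt)<0$ at every point of $\mathfrak L$.
\end{theorem}

The boundary of the lens corresponds to $\theta\to\pi$. In this limit $K\to\infty$ and $\rho\to e^\xi/(1+e^\xi)$. Then \eqref{eq:current} tends to $-\sss(1-\sss)/(\sss+u-\sss u)^2$, which is the formula of \cite[Theorem 7.1]{NP}.

Let us state what we do not prove. We do not show that the pure state of a given slope is unique. The Gaussian limit and the constant in (ii) are established for northwest paths, which include rows and columns, but not for the field on two-dimensional regions. Finally, Theorem \ref{thm:current} concerns the growth rate only, and we do not study the evolution in time.

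\subsection{Outline}

In Section \ref{sec:density} we study $\rho$ and prove Proposition \ref{prop:param}. Section \ref{sec:chain} describes the spectrum of the $q$-boson chain, and Section \ref{sec:sum} contains the main estimate. The pure states are constructed in Section \ref{sec:states}. We prove Theorem \ref{thm:liquid} in Section \ref{sec:fluct} and Theorem \ref{thm:current} in Section \ref{sec:current}.

\subsection{Notation}

Constants $c,C>0$ and those in $O(\cdot)$ may depend on $q,u,\theta$ and on fixed rapidities and test functions. They never depend on the length $N$ of the chain or on the eigenvector. We always take $N$ large. Fourier transforms on $\R$, $\Z$ and $\Z/N\Z$ use the kernel $e^{-\ii kj}$ with no prefactor.

\section{The density function}\label{sec:density}

\subsection{Dressing}

Let $I=[\theta_-,\theta_+]$ have length $2\theta<2\pi$. For a smooth function $f$, define $f^\dr$ on $\R$ by
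\[
f^\dr(p)-\int_I\kappa(p-p')f^\dr(p')\,dp'=f(p).
\]
The integral operator has norm less than one on $C(I)$, so the solution exists, is unique, and is given by a Neumann series. Put $Z=1^\dr$, so that $Z(\theta_\pm)=\sqrt K$, and
\[
\langle f\rangle=\frac1{2\pi}\int_IfZ=\frac1{2\pi}\int_If^\dr.
\]
Let $R(\cdot,p')=\kappa(\cdot-p')^\dr$ be the symmetric resolvent kernel, and write $\partial_\pm=\partial/\partial\theta_\pm$. Differentiating the equation gives $\partial_\pm f^\dr(p)=\pm R(p,\theta_\pm)f^\dr(\theta_\pm)$. With translation invariance, this yields
\begin{equation}\label{eq:endpoints}
\partial_\pm\langle f\rangle=\pm\frac{\sqrt K}{2\pi}f^\dr(\theta_\pm),\qquad (\partial_++\partial_-)\langle f\rangle=\langle f'\rangle .
\end{equation}
It also gives $K'/K=4R(\theta_+,\theta_-)$ and
\begin{equation}\label{eq:wave}
4\,\partial_-\partial_+\langle f\rangle=-\frac{K'}K(\partial_+-\partial_-)\langle f\rangle .
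\end{equation}

From now on $I=[-\theta,\theta]$. Since $\kappa(p-p')>\kappa(p+p')$ on $(0,\pi)^2$,
\begin{equation}\label{eq:odd}
f\text{ odd and }f\ge0\text{ on }(0,\pi)\quad\Longrightarrow\quad f^\dr\ge f\text{ on }(0,\pi).
\end{equation}
Define $m(\theta)=\langle1\rangle$, $v=2\sin^\dr(\theta)/\sqrt K>0$, and $D=\langle\cos\rangle$. By \eqref{eq:endpoints},
\begin{equation}\label{eq:DvK}
m'(\theta)=\frac K\pi,\qquad D=\frac{vK}{2\pi}.
\end{equation}

\begin{lemma}\label{lem:pde}
The function $\rho$ is real analytic and satisfies
\begin{equation}\label{eq:pde}
\rho_{\xi\xi}+\rho_{\theta\theta}-\frac{K'}{K}\rho_\theta=0.
\end{equation}
Let $g$ be a smooth $2\pi$-periodic function equal to $\log(1-xe^{\ii p})$ near $[\theta,2\pi-\theta]$, and let $f=\kappa*g-g$, with convolution over a period. Then
\begin{equation}\label{eq:zeta}
(f')^\dr(\theta)=-\sqrt K\,\zeta_x,\qquad (f')^\dr(-\theta)=\sqrt K\,\bar\zeta_x.
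\end{equation}
\end{lemma}

\begin{proof}
Analyticity follows by rescaling $I$ to $[-1,1]$ in the integral equation. For periodic $G$, the equation for $Z$ gives
\begin{equation}\label{eq:holes}
\int_\theta^{2\pi-\theta}GZ=\int_0^{2\pi}G+2\pi\langle\kappa*G-G\rangle .
\end{equation}
Formula \eqref{eq:rho} reads $\rho=\frac1{2\pi}\int_\theta^{2\pi-\theta}\partial_\xi\log(1-e^{\xi+\ii p})Z(p)\,dp$, and $\partial_\xi=-\ii\partial_p$ on this logarithm. Hence $\rho=-\ii\langle f'\rangle$, $\rho_\xi=-\langle f''\rangle$, and $\rho_{\xi\xi}=\ii\langle f'''\rangle$. Since $\partial_\theta=\partial_+-\partial_-$, \eqref{eq:zeta} follows from \eqref{eq:endpoints}. Equation \eqref{eq:pde} follows from \eqref{eq:wave} and $4\partial_-\partial_+=(\partial_++\partial_-)^2-\partial_\theta^2$.
\end{proof}

\subsection{Critical points}

By \eqref{eq:holes}, $Z/2\pi$ is a probability density on $[\theta,2\pi-\theta]$. Also, $\max Z/\min Z\le\max\kappa/\min\kappa$. So as $\theta\to\pi$ we have $K\asymp(\pi-\theta)^{-2}$ and $\rho\to e^\xi/(1+e^\xi)$. As $\theta\to0$ we have $Z\to1$, so $\rho\to\one_{\xi>0}$ and $\rho_\xi\to0$, locally uniformly in $\xi\ne0$. It also follows from \eqref{eq:rho} that $\rho$ is bounded.

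Consider the diffusion in the strip whose generator is the operator in \eqref{eq:pde}. Its two coordinates are independent, and the first is a Brownian motion. The scale function $\int K\,d\theta$ of the second diverges at $\pi$ and is regular at $0$. Thus the diffusion leaves the strip in finite time through $\theta=0$, and $\rho$ is the probability that it leaves through the half-line $\xi>0$. In particular, $\rho_\xi>0$, and $\rho(\cdot,\theta)$ maps $\R$ onto $(0,1)$.

The next lemma is a version of the classical count of nodal sectors, cf.\ \cite{Ale}.

\begin{lemma}\label{lem:sectors}
Let $w=a\rho(\xi,\theta)+b\rho(\xi+\lambda,\theta)+c\rho_\xi(\xi+\lambda,\theta)-d$, where $c\ge0$ and $(a,b,c)\ne0$. Let $w_0=a\one_{\xi>0}+b\one_{\xi>-\lambda}-d$. Suppose that, up to finitely many points, $\{w_0\le0\}$ is a union of $r$ intervals, none of which contains $-\lambda$ if $c>0$. Then every zero of $w$ in the strip has order at most $r$.
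\end{lemma}

\begin{proof}
The function $w$ is analytic and nonconstant. At a zero of order $l$, its leading Taylor polynomial is harmonic. So $2l$ short rays leave this point, and the signs of $w$ on them alternate.

Start the diffusion at the end of a negative ray. As $w$ is bounded below, it is a supermartingale along the diffusion. By optional stopping, some path inside $\{w<0\}$ leads from the ray to a boundary point in one of the $r$ intervals.

If $l>r$, two such paths end in the same interval. From the two rays, the two paths and a compact piece of that interval we extract a Jordan curve passing through the zero along both rays. On this curve $w\le0$ (with $w_0\le0$ almost everywhere on the boundary piece), and inside it $w$ is bounded. Optional stopping gives $w\le0$ inside. But the curve encloses the beginning of a positive ray, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:param}]
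If the Jacobian vanishes at a point, then some $w$ with $c=0$ has a zero of order at least two. The step function $w_0$ has three pieces, so one of $\{w_0\le0\}$ and $\{w_0\ge0\}$ is an interval. This contradicts Lemma \ref{lem:sectors}, applied to $w$ or $-w$.

Fix $\sss\in(0,1)$ and solve $\rho(\xi,\theta)=\sss$ for $\xi=\xi(\theta)$. Along this curve $d\ttt/d\theta\ne0$. As $\theta\to0$ we have $\xi\to0$ and $\ttt\to1$. As $\theta\to\pi$ we have $\ttt\to\varphi(\sss)$. So the map is a bijection onto $\mathfrak L$.
\end{proof}

\section{The $q$-boson chain}\label{sec:chain}

\subsection{Transfer matrices}

Fix $\theta$, and let $n=\lfloor m(\theta)N\rfloor$. A configuration $\eta$ places $n$ particles on $\Z/N\Z$, with any number $\eta_j$ at the site $j$. The edge from $j$ to $j+1$ is called the bond $j$.

A row with \emph{rapidity} $x>0$ has one vertex at each site. At a vertex, $l\ge0$ particles enter from below and $i\in\{0,1\}$ from the left, while $l'\ge0$ leave upwards and $i'\in\{0,1\}$ to the right, with $l+i=l'+i'$. The weight is $x^{i'}$ if $l=l'$, and $x^{i'}\sqrt{1-q^{\max(l,l')}}$ otherwise. Let $T(x)(\eta,\eta')$ be the partition function of a periodic row with $\eta$ below and $\eta'$ above.

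Let $y=x/u$. Stack the rows $x$ and $y$ at a site with $l$ particles, and suppose that exactly one of the two lines is occupied on each side. The Yang--Baxter relation reads
\begin{equation}\label{eq:RLL}
\begin{pmatrix}x&(1-q^{l+1})y\\(1-q^l)x&y\end{pmatrix}\mathsf R
=\mathsf R\begin{pmatrix}x&(1-q^{l})y\\(1-q^{l+1})x&y\end{pmatrix},
\qquad \mathsf R=\begin{pmatrix}\delta_1&1-\delta_1\\1-\delta_2&\delta_2\end{pmatrix}.
\end{equation}
Matrix rows and columns record the occupied line on the left and on the right. The line $x$ is the lower one on the left-hand side, and the upper one on the right-hand side. The relation follows from $\delta_1=q\delta_2$ and $x(1-\delta_1)=y(1-\delta_2)$. For other numbers of occupied lines it is trivial or reduces to
\begin{equation}\label{eq:stoch}
\mathsf R\,(1,1)^{\mathsf T}=(1,1)^{\mathsf T},\qquad (x,y)\,\mathsf R=(x,y).
\end{equation}
Hence the matrices $T(x)$ commute. They are normal, since $T(x)^*=x^NT(1/x)$. We have
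\[
T(x)=1+(1-q)xA+O(x^2),\qquad A=\sum_jA_j,\qquad A_j(\eta,\eta')=\frac{\sqrt{(1-q^{\eta_j})(1-q^{\eta_{j+1}+1})}}{1-q},
\]
where $\eta'$ is obtained by one hop from $j$ to $j+1$, and all other entries of $A_j$ vanish. The nonzero entries lie in $[1,(1-q)^{-1}]$. Let $(UF)(\eta)$ be the value of $F$ at the configuration shifted one step to the right.

\subsection{Bethe ansatz}

Let $\Psi_z(\eta)=\prod_j(q;q)_{\eta_j}^{1/2}\,\mathsf P_\eta(z_1,\dots,z_n;q)$. Here $\mathsf P_\eta$ is the Hall--Littlewood polynomial indexed by the partition with $\eta_j$ parts equal to $j$, $0\le j<N$. We use the algebraic Bethe ansatz in the following form \cite{BIK,Tsi,Kor}. If the $z_a$ are distinct and
\begin{equation}\label{eq:BAE}
z_a^N=\prod_{b\ne a}\frac{qz_a-z_b}{z_a-qz_b},\qquad a=1,\dots,n,
\end{equation}
then $\Psi_z$ is an eigenvector of $U$, $A$ and $T(x)$. The eigenvalues are $\prod z_a$, $\sum z_a$ and $\Lambda(x)$, where
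\begin{equation}\label{eq:TQ}
\Lambda(x)Q(x)=Q(qx)+q^nx^NQ(x/q),\qquad Q(x)=\prod_a(1-xz_a).
\end{equation}
Put $\vartheta(p)=2\pi\int_0^p\kappa$. Equations \eqref{eq:BAE} hold for $z_a=e^{\ii p_a}$ if
\begin{equation}\label{eq:logBAE}
Y(p_a)=2\pi\Bigl(a-\frac{n+1}2+d_a\Bigr),\qquad Y(p)=Np+\sum_b\vartheta(p-p_b),
\end{equation}
with $d\in\Z^n$. For every $d\in\R^n$ this system has a unique real solution, as it describes the minimum of a uniformly convex function \cite{YY}. Note that $N\le Y'\le CN$, that each derivative of $Y$ is $O(N)$, and that $Y(p+2\pi)=Y(p)+2\pi(N+n)$.

These solutions give an orthogonal eigenbasis, by the following argument (cf.\ \cite{vD}). Integer vectors with $d_1\le\dots\le d_n\le d_1+N$ correspond to solutions with $p_1<\dots<p_n<p_1+2\pi$. Modulo $(1,\dots,1)$ there are $\binom{N+n-1}{n-1}$ such vectors. Replacing $p_1$ by $p_1+2\pi$ and relabeling adds $N$ to $\sum d_a$. So there are $\frac Nn\binom{N+n-1}{n-1}=\binom{N+n-1}n$ distinct sets $\{z_a\}$, which is the number of configurations. Each $\Psi_z$ is nonzero, since $\mathsf P_\eta=1$ when all particles are at $0$. Finally, \eqref{eq:TQ} determines the coefficients of $Q$ recursively from $\Lambda$, so distinct sets have distinct $\Lambda$.

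Let $\Omega>0$ be the unit Perron--Frobenius vector of $A+A^*$. It corresponds to $d=0$. At $q=0$ this is clear, since $\vartheta(p)=p$. It persists for $q<1$ because the top eigenvalue is simple and the solutions of \eqref{eq:logBAE} are continuous in $q$. Denote the corresponding roots by $p_a^0$, and write $A\Omega=E\Omega$ and $T(x)\Omega=\Lambda_0(x)\Omega$. To each eigenvector we attach the numbers
\[
\alpha=\sum_az_a-E,\qquad \omega=-2\Re\alpha\ge0,\qquad k=\arg\prod_az_a\in(-\pi,\pi],\qquad X_x=\frac{\Lambda(x)}{\Lambda_0(x)}.
\]

The $N+n$ points of $\R/2\pi\Z$ at which $e^{\ii Y}=(-1)^{n+1}$ are called \emph{vacancies}. The $N$ vacancies which are not roots are called \emph{holes}. By \eqref{eq:TQ},
\begin{equation}\label{eq:Lambda}
\Lambda(x)=\prod_{\text{holes }p}(1-xe^{\ii p}).
\end{equation}
For smooth periodic $g$, the sum of $g$ over the vacancies is $\frac1{2\pi}\int_0^{2\pi}gY'+O(N^{-2})$ by the Euler--Maclaurin formula. Thus
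\begin{equation}\label{eq:ph}
\sum_{\text{holes}}g(p)=\frac N{2\pi}\int_0^{2\pi}g+\sum_a(\kappa*g-g)(p_a)+O(N^{-2}).
\end{equation}

\begin{lemma}\label{lem:ground}
For $\Omega$ we have $Y'/N=Z+O(1/N)$ uniformly, and $p_n^0=-p_1^0=\theta+O(1/N)$. For $f\in C^2$ we have $N^{-1}\sum_af(p_a^0)=\langle f\rangle+O(\|f\|_{C^2}/N)$.
\end{lemma}

\begin{proof}
Define $\theta_N$ by $Y(\theta_N)=\pi n$. It is bounded away from $\pi$, since $Y(\pi)-Y(\theta_N)=\pi N$. The midpoint rule gives $\sum_af(p_a^0)=\frac1{2\pi}\int_{-\theta_N}^{\theta_N}fY'+O(\|f\|_{C^2}/N)$. So $Y'/N$ solves the equation for $Z$ on $[-\theta_N,\theta_N]$ up to $O(N^{-2})$, and $n/N=m(\theta_N)+O(N^{-2})$. Since $m'\ge1/\pi$, we get $\theta_N=\theta+O(1/N)$.
\end{proof}

\subsection{Estimates on the spectrum}

Call the roots outside $I$ and the holes inside $I$ the \emph{excitations} of an eigenvector. Let $\mathsf d$ be the sum of their distances to $\{\pm\theta\}$.

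\begin{lemma}\label{lem:global}
For all eigenvectors, $c\mathsf d-C/N\le\omega\le C\mathsf d+C/N$ and $|X_x|\le e^{-c\omega+C/N}$.
\end{lemma}

\begin{proof}
Let $f$ be smooth, even and periodic. Let $\epsilon=(f-f_0)^\dr$, where the constant $f_0$ is chosen so that $\epsilon(\pm\theta)=0$. Then
\[
\sum_a(f(p_a)-f_0)=\sum_a\epsilon(p_a)-\frac1{2\pi}\int_I\epsilon\,(Y'-N).
\]
As a function of $Y(p)$, the function $\epsilon\one_I$ is continuous, and its derivative has total variation $O(1/N)$. Hence $\frac1{2\pi}\int_I\epsilon Y'$ equals the sum of $\epsilon$ over the vacancies in $I$, up to $O(1/N)$. Subtracting the same identity for $\Omega$ and using Lemma \ref{lem:ground}, we get
\begin{equation}\label{eq:excit}
\sum_a\bigl(f(p_a)-f(p_a^0)\bigr)=\sum_{\text{roots}\notin I}\epsilon-\sum_{\text{holes}\in I}\epsilon+O(1/N).
\end{equation}
If $f'>0$ on $(0,\pi)$, then $\epsilon'=(f')^\dr\ge f'$ there by \eqref{eq:odd}. So $\epsilon$ is negative inside $I$ and positive outside, and $|\epsilon|$ is comparable to the distance to $\{\pm\theta\}$. The choice $f=-2\cos$ gives the first claim.

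For the second claim apply \eqref{eq:Lambda} and \eqref{eq:ph} with $g=\log|1-xe^{\ii p}|$. If $x\ne1$ and $x'=\min(x,1/x)$, then
\[
f=g-\kappa*g=\log|1-x'e^{\ii p}|-\log|1-qx'e^{\ii p}|.
\]
This function has positive derivative on $(0,\pi)$, so \eqref{eq:excit} applies.

If $x=1$, replace $g$ by a smooth even $\tilde g\ge g$ which is nondecreasing on $[0,\pi]$ and equals $g$ outside a small neighborhood of $0$. This gives an upper bound for $|\Lambda|$ which is exact for $\Omega$. The function $(\tilde g-\kappa*\tilde g)^\dr-\tilde g$ depends only on the values of $g$ outside $I$, and does so continuously. Therefore $\epsilon=\epsilon_1+\tilde g-g$, where $\epsilon_1$ is the limit of the previous functions $\epsilon$ as $x\to1$. We still have $\epsilon_1'>0$ on $(0,\pi)$, and $\epsilon_1-g$ is bounded. If the neighborhood is small, then $\epsilon\le-1$ on it, and the argument goes through.
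\end{proof}

\begin{proposition}\label{prop:low}
There is $\delta>0$ such that each eigenvector with $|\alpha|\le\delta$ has numbers $k_\pm\ge0$ with $k_++k_-+|\alpha|\le C\omega$ and
\begin{equation}\label{eq:low}
k=k_+-k_-,\qquad \omega=v(k_++k_-)+O(\omega^2),\qquad \log X_x=-\zeta_xk_+-\bar\zeta_xk_-+O(\omega^2).
\end{equation}
\end{proposition}

We call these eigenvectors \emph{good}, and the others \emph{bad}.

\begin{proof}
Let $d$ be a nondecreasing integer vector. Put $k_\pm=\frac{2\pi}N\sum_a\max(\pm d_a,0)$ and $\bar k=k_++k_-$. We first show that for smooth periodic $f$,
\begin{equation}\label{eq:linear}
\sum_a\bigl(f(p_a)-f(p_a^0)\bigr)=\frac{(f')^\dr(\theta)k_+-(f')^\dr(-\theta)k_-}{\sqrt K}+O(\bar k^2).
\end{equation}
We may assume $d\ne0$, so $\bar k\ge2\pi/N$. Solve \eqref{eq:logBAE} with $sd$ in place of $d$, for $s\in[0,1]$. Then $\dot p=2\pi G^{-1}d$, where $G_{ab}=Y'(p_a)\one_{a=b}-2\pi\kappa(p_a-p_b)$. The matrix $G$ is $N$ times the identity plus a graph Laplacian, so $G^{-1}$ has norm $1/N$ on $\ell^1$ and $\ell^\infty$. Hence $\|p(s)-p^0\|_1\le\bar k$, and the vector $NG^{-1}f'(p)$ varies by $O(\bar k)$ in $\ell^\infty$.

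By Lemma \ref{lem:ground}, at $s=0$ this vector has entries $((f')^\dr/Z)(p_a^0)+O(1/N)$. If $\pm d_a>0$, then $p_a^0=\pm\theta+O(\bar k)$, because $d$ is a nondecreasing integer vector. Integrating $\frac d{ds}\sum f(p_a)=2\pi\,d\cdot G^{-1}f'(p)$ proves \eqref{eq:linear}.

Now suppose $|\alpha|\le\delta$, and take the roots in $(-\pi,\pi]$. By Lemma \ref{lem:global}, $\mathsf d\le C\delta$. Vacancies are spaced at distances of order $1/N$, so there are at most $C\sqrt{\delta N}$ excitations. Moving the roots near each end of $I$ until they occupy consecutive vacancies therefore takes at most $C\delta N$ unit steps. So there is an integer $\ell$ with $\sum_a|d_a-\ell|\le C\delta N$.

The vector $(d_a-\ell)$ has roots $p_a-2\pi\ell/N$. By \eqref{eq:linear},
\[
e^{-2\pi\ii\ell/N}(E+\alpha)=E+O(\delta).
\]
Since $E\ge cN$, this forces $\ell\in N\Z$ if $\delta$ is small. Thus our eigenvector is described by a vector $d$ with $\bar k\le C\delta$.

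Summing \eqref{eq:logBAE} gives $k=k_+-k_-$. Formula \eqref{eq:linear} with $f=e^{\ii p}$ gives $\omega=v\bar k+O(\bar k^2)$ and $|\alpha|\le C\bar k$. All holes lie outside $[-\theta/2,\theta/2]$, since $\mathsf d$ is small. So the expansion of $\log X_x$ follows from \eqref{eq:Lambda}, \eqref{eq:ph}, \eqref{eq:linear} and \eqref{eq:zeta}.
\end{proof}

\section{Sum rules}\label{sec:sum}

\subsection{Height function of the chain}

Let $\pi_N=\Omega^2$, and identify $F\in L^2(\pi_N)$ with the vector $F\Omega$. Put
\[
\mathcal P_x=T(x)/\Lambda_0(x),\qquad H=2E-A-A^*,\qquad D_N=E/N=D+O(1/N).
\]
Then $\mathcal P_x$ is a Markov operator preserving $\pi_N$, with eigenvalues $X_x$. The operator $-H$ has eigenvalues $-\omega$ and generates a reversible Markov process. Its rates for a right and a left hop over the bond $j$ are $r_j^+=A_j\Omega/\Omega$ and $r_j^-=A_j^*\Omega/\Omega$. Both have mean $D_N$.

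Define the centered functions
\[
\hh_j(\eta)=\sum_{i=1}^N\Bigl(\frac{N+1}{2N}-\frac iN\Bigr)\eta_{j+i},\qquad \hh=\hh_0,\qquad \hh(\psi)=\sum_j\psi(j)\hh_j .
\]
A right hop over the bond $i$ changes $\hh_j$ by $\one_{i=j}-1/N$. Also, $\hh_{j-1}-\hh_j=\eta_j-n/N$ and $\sum_j\hh_j=0$.

For a function $\chi$ of the eigenvector, write $\chi F$ for the result of applying the corresponding multiplier to $F$. Then $\hh_j=e^{-\ii kj}\hh$ and $\hh(\psi)=\hat\psi(k)\hh$. Commuting $\hh_j$ with $A$ and $A^*$ gives
\begin{equation}\label{eq:rates}
\alpha\hh_j=r_j^+-D_N,\qquad \bar\alpha\hh_j=D_N-r_j^-,\qquad H\hh_j=r_j^--r_j^+.
\end{equation}
Let $\sigma_N$ be the spectral measure of $\hh$, so that $\|\chi\hh\|^2=\int|\chi|^2d\sigma_N$. It gives no mass to $k=0$.

\begin{lemma}\label{lem:fsum}
For each nonzero $k_0\in\frac{2\pi}N\Z\cap(-\pi,\pi]$ and each $r\in(0,1)$,
\begin{gather}
\int_{k=k_0}\omega\,d\sigma_N=\frac{D_N}N,\qquad \int_{k=k_0}\omega^2d\sigma_N\le\frac{C|k_0|}N,\label{eq:fsum}\\
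\int\Bigl(|\alpha|^2+\frac{|\alpha|^4}{k^2}\Bigr)d\sigma_N\le C,\qquad \int_{|k|\le r}|\alpha|^2d\sigma_N\le Cr^{4/3}.\label{eq:alpha}
\end{gather}
In particular, the bad eigenvectors have total mass $O(1)$.
\end{lemma}

\begin{proof}
For real $\psi$ with zero sum, the Dirichlet form of $\hh(\psi)$ is $D_N\sum\psi^2$. As $\sigma_N$ is invariant under complex conjugation of eigenvectors, the first identity follows.

Let $S_j=A_j-A_j^*$. The real numbers $c_j=\langle H\hh_0,H^2\hh_j\rangle=-\frac12\langle\Omega,[S_0,[H,S_j]]\Omega\rangle$ are bounded, even in $j$, and zero for $|j|>2$. They also sum to zero. So $\int_{k=k_0}\omega^3d\sigma_N\le Ck_0^2/N$, and the Cauchy--Schwarz inequality completes the proof of \eqref{eq:fsum}.

The vector $\alpha\hh=(A_0-D_N)\Omega$ has bounded norm, and $\alpha^2\hh=[A,A_0]\Omega=(U-1)[A_0,A_1]\Omega$. This gives the first bound in \eqref{eq:alpha}. For the second, we may assume $r^{1/3}\le\delta$. Where $|\alpha|\le r^{1/3}$, use $|\alpha|^2\le Cr^{1/3}\omega$ and \eqref{eq:fsum}. Elsewhere use $|\alpha|^2\le r^{4/3}|\alpha|^4/k^2$.
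\end{proof}

\subsection{Total mass}

We use Slavnov's scalar product formula \cite{Sla}. In our normalization it states that if $w$ solves \eqref{eq:BAE} on the unit circle and $z$ is arbitrary, then
\begin{equation}\label{eq:slavnov}
\sum_\eta\overline{\Psi_w(\eta)}\Psi_z(\eta)=\frac{C(w)}{\prod_{a<b}(z_a-z_b)}
\det\left[\frac{\prod_{l\ne b}(1-qz_a/w_l)-z_a^N\prod_{l\ne b}(q-z_a/w_l)}{1-z_a/w_b}\right]_{a,b=1}^n,
\end{equation}
where $C(w)$ does not depend on $z$. Splitting such a determinant into a Cauchy part and a smooth part is a standard step in the analysis of form factors \cite{KKMST}.

\begin{proposition}\label{prop:mass}
We have $\|\hh\|^2=\frac K{2\pi^2}\log N+O(1)$.
\end{proposition}

\begin{proof}
In this proof $p_a=p_a^0$, $w_a=e^{\ii p_a}$, and $Z_a=Y'(p_a)/N$. Take $z_a=e^{\ii\tau/N}w_a$, and let dots denote derivatives in $\tau$ at $0$. By homogeneity of $\mathsf P_\eta$, the left-hand side of \eqref{eq:slavnov} is proportional to the characteristic function of $N^{-1}\sum_{j=0}^{N-1}j\eta_j=\mathrm{const}-\hh_{-1}$. So its second logarithmic derivative at $0$ is $-\|\hh\|^2$.

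Powers of $e^{\ii\tau/N}$ do not affect this derivative, and the factor $\prod_{a,l}(1-qz_a/w_l)$ contributes $O(1)$. Put $F_a=Y(p_a+\tau/N)-Y(p_a)$ and $r=z_a/w_b$. The Bethe equations give $z_a^N\prod_l\frac{q-z_a/w_l}{1-qz_a/w_l}=-e^{\ii F_a}$. After removing the above factors and taking partial fractions, we are left with the determinant of
\[
\frac{e^{\ii F_a}-1}{1-r^{-1}}+\frac{re^{\ii F_a}}{q-r}-\frac{qr}{1-qr}.
\]
Divide the row $a$ by $G_a=(e^{\ii F_a}-1)/(1-e^{-\ii\tau/N})$. We have $G_a(0)=NZ_a$, and the second derivative of $\log G_a$ at $0$ is $-Z_a^2/12+O(1/N)$. The resulting matrix is $M=\mathcal C+\mathcal S$, where
\[
\mathcal C_{ab}=\frac{1-e^{-\ii\tau/N}}{1-r^{-1}},\qquad \mathcal C_{aa}=1,\qquad \mathcal C(0)=\mathrm{Id}.
\]

The entries of $N\mathcal S(0)$, $N\dot{\mathcal S}$ and $N\ddot{\mathcal S}$ are smooth periodic functions of $p_b$, uniformly in $a$ and $N$. Expanding them in Fourier series shows that $\mathcal S(0)$, $\dot{\mathcal S}$ and $\ddot{\mathcal S}$ have bounded trace norms. The matrix $M(0)$ equals $\operatorname{diag}(NZ_a)^{-1}G$, where $G\ge N$ is the matrix from the proof of Proposition \ref{prop:low}. So $M(0)^{-1}-\mathrm{Id}$ also has bounded trace norm.

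For $a\ne b$ we have $\dot{\mathcal C}_{ab}=\frac\ii N(1-e^{-\ii(p_a-p_b)})^{-1}$. The roots are $c/N$-separated on the circle, so $\dot{\mathcal C}$ has bounded operator norm by Hilbert's inequality for the cosecant \cite{MV}. The same holds for $\ddot{\mathcal C}$, whose entries are $O((a-b)^{-2})$. Therefore
\[
\tr(M^{-1}\ddot M)-\tr\bigl((M^{-1}\dot M)^2\bigr)=\tr\ddot{\mathcal C}-\tr(\dot{\mathcal C}^2)+O(1).
\]
Since $\tr\ddot{\mathcal C}=0$, we obtain
\begin{equation}\label{eq:varh}
\|\hh\|^2=\sum_a\frac{Z_a^2}{12}-\sum_{a\ne b}\frac1{4N^2\sin^2\frac{p_a-p_b}2}+O(1).
\end{equation}

The root $p_a$ is a uniformly smooth function of $a/N$, with derivative $2\pi/Z_a$, and $|p_a-p_b|$ stays away from $2\pi$. Taylor expansion at the midpoint shows that a term of the double sum equals $\frac{Z_aZ_b}{4\pi^2(a-b)^2}+O(N^{-2})$. With the same error we may replace $Z_aZ_b$ by $(Z_a^2+Z_b^2)/2$. As $\sum_{j\ne0}j^{-2}=\pi^2/3$, the terms of order $N$ in \eqref{eq:varh} cancel, leaving
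\[
\|\hh\|^2=\frac1{4\pi^2}\sum_aZ_a^2\Bigl(\frac1a+\frac1{n+1-a}\Bigr)+O(1).
\]
Finally, $Z_a^2=Z_{n+1-a}^2=K+O(a/N)$ by Lemma \ref{lem:ground}.
\end{proof}

\subsection{Comparison of the two rules}

\begin{proposition}[Main estimate]\label{prop:main}
Uniformly in $N$,
\begin{equation}\label{eq:main}
\int\Bigl|\frac{\omega}{v|k|}-1\Bigr|\,d\sigma_N\le C.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:fsum} and \eqref{eq:DvK},
\[
\int\frac\omega{v|k|}\,d\sigma_N=\sum_{k\ne0}\frac{D_N}{Nv|k|}=\frac K{2\pi^2}\log N+O(1).
\]
So by Proposition \ref{prop:mass} the integral in \eqref{eq:main} is bounded if we omit the absolute value. The negative part of the integrand is at most $C\omega$ on good eigenvectors, by \eqref{eq:low}, and at most $1$ on bad ones. Its integral is bounded by Lemma \ref{lem:fsum}.
\end{proof}

Combining \eqref{eq:main} with \eqref{eq:fsum}, we get $\sigma_N(r\le|k|\le2r)\le C$ for all $r>0$, and
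\begin{equation}\label{eq:number}
\Var(\eta_1+\dots+\eta_j)=\int|1-e^{\ii kj}|^2d\sigma_N\le C\log(2+j).
\end{equation}

\section{Construction of the pure states}\label{sec:states}

\subsection{Sites with many particles}

\begin{lemma}\label{lem:heavy}
\begin{enumerate}[\rm(a)]
\item We have $\E[(r_j^\pm)^2;\,r_j^\pm>M]\le C/M$. For every set $B$, the image of $B$ under a given hop has probability at most $C\pi_N(B)^{1/3}$.
\item For all $M$ and $\varepsilon>0$ there is $R$ such that, for large $N$, with probability at least $1-\varepsilon$ both $[-R,0]$ and $[1,R]$ contain a site with at least $M$ particles.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\eta'$ be obtained from $\eta$ by a given hop over the bond $j$. A trajectory of $e^{-\tau H}$ from $\eta$ on $[0,1]$ has density $e^{-2E}\Omega(\text{endpoint})/\Omega(\eta)$ times the product of the entries of $A+A^*$ along its jumps.

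Let $p(\eta)$ be the probability that no jump involves the sites $j,j+1$ before time $2\varepsilon\le1$. Such a trajectory gives one from $\eta'$, by inserting the reverse hop at any time in $[0,2\varepsilon]$. This operation is injective, and the inserted entry is at least $1$. Hence $\Omega(\eta')\ge2\varepsilon p(\eta)\Omega(\eta)$. By stationarity $\E(1-p)\le C\varepsilon$, so
\[
\pi_N\bigl(\Omega(\eta')<\varepsilon\Omega(\eta)\bigr)\le C\varepsilon.
\]
Now $\E[(\Omega(\eta')/\Omega(\eta))^2;B]$ is the probability of the image of $B$. The last bound, applied to the reverse hop, gives the first claim. So the image of any $B$ has probability at most $M^2\pi_N(B)+C/M$, which gives the second.

(b) Consider a local weak limit of $\pi_N$. It is translation invariant. By \eqref{eq:number} it is almost surely nonempty, and by (a) hops preserve its null sets. Suppose that $\sup_j\eta_j=M'<\infty$ with positive probability. By recurrence there are infinitely many particles. Finitely many hops then produce a configuration in which the value $M'+1$ occurs, but only finitely often. Such configurations form a null set by translation invariance, a contradiction. So $\eta$ is unbounded, and by recurrence it is unbounded in both directions. Claim (b) follows by compactness.
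\end{proof}

\subsection{Infinite volume limit}

Fix a free ultrafilter, and let $\lim_N$ denote limits along it. Let $(\mathfrak X,\boldsymbol\pi)$ be the ultraproduct of the probability spaces given by $\pi_N$, with its Loeb measure \cite{Loeb}. We use the following standard facts. A uniformly bounded sequence of functions $F_N$ defines an element of $L^\infty(\boldsymbol\pi)$ with integral $\lim_N\E F_N$, and every element of $L^\infty(\boldsymbol\pi)$ arises in this way.

Call a sequence \emph{regular} if it can be approximated by bounded sequences in the seminorm $\lim_N\|\cdot\|$. This is the case if $|F_N|^2$ is uniformly integrable. Regular sequences represent the elements of $L^2(\boldsymbol\pi)$, with the same norm. The Markov operators $e^{-\tau H}$, $U$, $\mathcal P_x$ and their adjoints preserve regularity, and so do continuous functions of them. They define commuting normal operators on $L^2(\boldsymbol\pi)$.

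Now fix $\xi$, and let $x=e^\xi$, $y=x/u$. Let $\II$ be the $\sigma$-algebra of sets invariant under both $\mathcal P_x$ and $\mathcal P_y$. For $\iota\in\mathfrak X$ write
\[
\E_\iota F=\E[F\mid\II](\iota),\qquad \|F\|_\iota^2=\E_\iota|F|^2.
\]
By Lemma \ref{lem:global}, sets in $\II$ are also invariant under $e^{-\tau H}$. So multiplication by their indicators commutes with $e^{-\tau H}$, $\mathcal P_x$, $\mathcal P_y$, and with the joint spectral projections of these operators.

Bad eigenvectors can have small $\omega$. The next lemma shows that these do not contribute in the limit. Its proof is of the Mermin--Wagner type, cf.\ \cite{PS}.

\begin{lemma}\label{lem:nozero}
We have $\lim_{\varepsilon\to0}\lim_N\sigma_N(\omega\le\varepsilon,\ |\alpha|>\delta)=0$.
\end{lemma}

\begin{proof}
Let $w=(\alpha-\bar\alpha)\alpha\hh$, which corresponds to the vector $[A-A^*,A_0]\Omega$. It is bounded by a finite sum of terms $C\Omega(\eta')/\Omega(\eta)$, with $\eta'$ obtained from $\eta$ by two given hops. So it is regular by Lemma \ref{lem:heavy}(a). It suffices to show that $w$ is orthogonal to every bounded real $g$ fixed by the semigroup $e^{-\tau H}$. Indeed, then $\|e^{-\tau H}w\|\to0$ as $\tau\to\infty$, while $|(\alpha-\bar\alpha)\alpha|\ge\delta^2$ on the set in question if $\varepsilon$ is small.

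Applying $\int_0^1e^{-\tau H}d\tau$ to a bounded representative of $g$, we get a representative $g_N$ for which
\begin{equation}\label{eq:rep}
g_N\text{ and }Hg_N\text{ are uniformly bounded},\qquad \lim_N\|Hg_N\|=0.
\end{equation}
Its Dirichlet form tends to zero, and $(r_j^\pm)^2$ is uniformly integrable. Hence $\lim_N\|[S_j,g_N]\Omega\|=0$.

Let $\psi$ be real, finitely supported, and equal to $1$ on $\{-1,0,1\}$. Put $S(\psi)=\sum\psi(j)S_j$. Then $w\Omega=[S(\psi),A_0]\Omega$ and $S(\psi)^*=-S(\psi)$. By \eqref{eq:rates} and \eqref{eq:fsum},
\[
|\langle g,w\rangle|^2\le C\|g\|_\infty^2\lim_N\|S(\psi)\Omega\|^2\le C\|g\|_\infty^2\int_{-\pi}^\pi|\hat\psi(k)|^2|k|\,dk.
\]
A logarithmic cutoff $\psi$ makes the last integral arbitrarily small.
\end{proof}

Suppose that $|\chi|^2\le C\omega$ on good eigenvectors and $|\chi|\le C|\alpha|$ on bad ones. Lemmas \ref{lem:fsum} and \ref{lem:nozero} give
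\begin{equation}\label{eq:IR}
\lim_{\varepsilon\to0}\lim_N\|\one_{\omega\le\varepsilon}\,\chi\hh\|=0.
\end{equation}
So $\chi\hh$ is asymptotically orthogonal to $\II$-measurable functions. If $\chi$ is also a bounded continuous function of $\omega$, $e^{\ii k}$ and finitely many of the $X_{x'}$, then $\chi\hh$ is regular. This follows from \eqref{eq:IR} and the regularity of $H\hh=r_0^--r_0^+$.

\subsection{Inserting six vertex crossings}\label{sub:diagrams}

A \emph{diagram} is a finite family of lines with positive rapidities, running from left to right, with finitely many crossings of neighboring lines. At each crossing, the line arriving from below must have the smaller rapidity. If the two rapidities are $x'<x''$, the crossing has weights $w_{x'/x''}$, with the first line in the role of the vertical one.

A rectangle of the six vertex model is a diagram whose columns have rapidity $x$ and whose rows have rapidity $y$. Its lines are ordered from the southeast corner to the northwest corner.

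Consider the stationary Markov chain which makes one step $\mathcal P_{x'}$ for each line of a diagram, together with the horizontal edges of its rows. Its \emph{data} are the initial configuration $\eta$, the final configuration $\eta'$, and the number of occupied lines over the bond $0$. They determine the number of occupied lines over every bond. By the Yang--Baxter relation, their law does not depend on the order of the lines.

Given the data and an order, the vertices at a site form a matrix $\mathsf L$, indexed by the sets of occupied lines on its two sides. If $\mathsf R$ is the matrix of the whole diagram, then \eqref{eq:RLL} gives
\begin{equation}\label{eq:push}
\mathsf L^{\mathrm{left}}\,\mathsf R=\mathsf R\,\mathsf L^{\mathrm{right}}
\end{equation}
for the orders at its left and right ends.

At a site with at least $M$ particles, the entries of $\mathsf L$ are $1+O(q^M)$ times those of a matrix $\mathsf L^\infty$. An entry of $\mathsf L^\infty$ is the product of the rapidities of the lines occupied on the right. This matrix has rank one and does not depend on the order. By \eqref{eq:stoch}, it absorbs crossings on either side. (A site with infinitely many particles is used in a similar way in \cite{BBW}.)

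Define the \emph{cut law} as follows. Insert the diagram into the bond $0$, and replace $\mathsf L$ by $\mathsf L^\infty$ at the first site where $\eta$ is maximal. Going right from the diagram to this cut, use the order at the right end of the diagram. On the rest of the ring use the order at its left end. Take the resulting Boltzmann measure with the given data.

By Lemma \ref{lem:heavy}(b), for any fixed $M$ we may assume that the cut has at least $M$ particles. The cut law has the following properties.
\begin{enumerate}[(A)]
\item Its partition function is $1+O(q^M)$ times that of the ring without the diagram. Adding crossings at either end of the diagram does not change the law of the original part. For both claims, push the crossings to the cut using \eqref{eq:push}.
\item Making a second cut, at another site with at least $M$ particles, changes the law by $O(q^M)$ in total variation. As $\mathsf L^\infty$ has rank one, the law of the diagram then depends only on the data along the arc between the cuts which contains it. In particular, the choice of the first cut matters only up to $O(q^M)$.
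\end{enumerate}

For a function $F$ of the edges of a diagram, let $\mathcal P_F(\eta,\eta')$ be the transition probability of the chain times the conditional mean of $F$ given $\eta,\eta'$. This kernel defines an operator on $L^2(\boldsymbol\pi)$. Suppose that a diagram consists of two parts, one above the other, and that $F$ and $F'$ depend on the lower and the upper part. By (B) we can use a common cut for both parts. The weights then factorize, and (A) gives
\begin{equation}\label{eq:stack}
\mathcal P_{FF'}=\mathcal P_F\mathcal P_{F'}\quad\text{on }L^2(\boldsymbol\pi).
\end{equation}

For a function $F$ of a six vertex rectangle, define
\[
\mu_\iota(F)=\E_\iota[\mathcal P_F1].
\]

\begin{proposition}\label{prop:pure}
For almost every $\iota$, this formula defines a pure state $\mu_\iota$ of slope $(\rho(\xi,\theta),\rho(\xi+\lambda,\theta))$.
\end{proposition}

\begin{proof}
On each rectangle we get a probability measure with the Gibbs property, since cut laws have this property. A larger rectangle is obtained from a smaller one by adding lines below and above, and then crossings at both ends. By (A) and \eqref{eq:stack}, this replaces $\mathcal P_F1$ by $\mathcal P_x^a\mathcal P_y^b\mathcal P_F1$, which does not affect $\E_\iota$. So the measures are consistent. They do not depend on the position of the rectangle, and thus define a translation invariant Gibbs measure.

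Let $F$ and $F'$ be local functions, and place the rectangle of $F'$ at $a$ steps west and $b$ steps north of the rectangle of $F$, corner to corner. The mean of their product is $\E_\iota[\mathcal P_F\mathcal P_x^a\mathcal P_y^b\mathcal P_{F'}1]$. The kernel $\mathcal P_F$ is dominated by a multiple of a product of $\mathcal P_x$ and $\mathcal P_y$, so it commutes with $\II$-measurable functions. By the mean ergodic theorem, the averages over $0\le a,b<R$ converge in $L^2(\boldsymbol\pi)$ to $\mu_\iota(F)\mu_\iota(F')$. They also converge for each $\iota$, by the ergodic theorem for $\mu_\iota$. Hence $\mu_\iota$ is almost surely ergodic.

Consider one step $\eta\to\eta'$ with any rapidity $x'$. Let $e_j$ be the occupation of the bond $j$ in this row. Then
\begin{equation}\label{eq:edge}
e_0-\frac1N\sum_je_j=\hh(\eta')-\hh(\eta).
\end{equation}
Given $\eta$, the sum $\sum_je_j$ has generating function $s\mapsto\Lambda_0(sx')/\Lambda_0(x')$. By \eqref{eq:Lambda} and Lemma \ref{lem:ground}, $\frac1N\sum_je_j\to\rho(\log x',\theta)$ in $L^2$. By \eqref{eq:IR}, $\E_\iota[(X_{x'}-1)\hh]=0$. Therefore
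\begin{equation}\label{eq:density}
\E_\iota[\mathcal P_{e_0}1]=\rho(\log x',\theta).
\end{equation}
Taking $x'=x$ and $x'=y$ gives the slope.
\end{proof}

In the remaining sections we show that almost every $\mu_\iota$ satisfies Theorems \ref{thm:liquid} and \ref{thm:current}.

\section{Height fluctuations}\label{sec:fluct}

\subsection{Scaling limit of the spectral measure}

Let $\sigma$ be $\omega^{-2}$ times the spectral measure of $H\hh\in L^2(\boldsymbol\pi)$ in the variables $(\omega,X_x,X_y)$. It is the limit of $\sigma_N$ on $\{0<\omega<\infty\}$, and $\chi\hh$ is defined for $\chi\in L^2(\sigma)$. Spectral projections commute with $\II$-measurable functions. So $\sigma$ is the average of measures $\sigma_\iota$ satisfying
\[
\E_\iota\bigl[\,\overline{\chi\hh}\cdot\chi'\hh\,\bigr]=\int\bar\chi\chi'\,d\sigma_\iota.
\]

Let $\beta$ be the distance, truncated at $1$, from $\frac v\omega(1-X_x,1-X_y)$ to the set $\{(\zeta_x,\zeta_y),(\bar\zeta_x,\bar\zeta_y)\}$. On good eigenvectors, \eqref{eq:low} gives $2v\min(k_+,k_-)=\omega-v|k|+O(\omega^2)$, and so $\beta\le C|\frac\omega{v|k|}-1|+C\omega$. By Proposition \ref{prop:main} and Lemmas \ref{lem:global} and \ref{lem:fsum}, almost surely
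\begin{equation}\label{eq:beta}
\int(\beta+\omega)\,d\sigma_\iota<\infty,\qquad |X_x|,|X_y|\le e^{-c\omega}\quad\sigma_\iota\text{-a.e.}
\end{equation}

Call a family $F_L\in L^2(\boldsymbol\pi)$, defined for large $L$, \emph{negligible} if $\sum_j\sup_{2^j\le L<2^{j+1}}\|F_L\|^2<\infty$. Given countably many negligible families, we can choose $L_i\to\infty$ with $L_{i+1}/L_i\to1$ such that $\sum_i\|F_{L_i}\|^2<\infty$ for each of them. For this, put a slowly growing number of points in each dyadic interval. Then almost surely $\|F_{L_i}\|_\iota\to0$. We fix such a sequence for all the families used below.

Let $\mathcal S_0$ be the space of real functions $\psi$ on $\R$ with $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. Let $\psi_L$ be the $N$-periodization of $j\mapsto L^{-1}\psi(j/L)$. For large $L$ we have $\hh(\psi_L)=\hat\psi(Lk)\hh$, and this sequence is regular. For $\zeta\in\mathbb C$ write $\zeta[k]=|k|\Re\zeta+\ii k\Im\zeta$.

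\begin{proposition}\label{prop:scaling}
Almost surely, for every bounded continuous $G$ on $(0,\infty)\times\mathbb C^2$ with compact support in the first variable,
\[
\lim_{L\to\infty}\int G\bigl(L\omega,L(1-X_x),L(1-X_y)\bigr)\,d\sigma_\iota=\frac K{4\pi^2}\int_\R G\bigl(v|k|,\zeta_x[k],\zeta_y[k]\bigr)\frac{dk}{|k|}.
\]
\end{proposition}

\begin{proof}
For $F=\hh(\psi_L)$ we have $2F\,HF=H(F^2)+\sum_j\psi_L(j)^2(r_j^++r_j^-)$. Integrate this against a bounded $\II$-measurable $g$, represented as in \eqref{eq:rep}. The first term on the right contributes $\lim_N\E[F^2Hg_N]=0$, since $F$ is regular. In the second term we may replace $r_j^\pm$ by $D$, by \eqref{eq:rates} and \eqref{eq:IR}. So for large $L$,
\begin{equation}\label{eq:condsum}
\|(LH)^{1/2}\hh(\psi_L)\|_\iota^2=D\int\psi^2.
\end{equation}

Take $\hat\psi(k)=\chi(v|k|)$ with a real $\chi\in C_c^\infty(0,\infty)$. Pointwise,
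\[
\sum_j\sup_{2^j\le L<2^{j+1}}(1+L\omega)\,\bigl|\chi(Lv|k|)-\chi(L\omega)\bigr|^2\le C\Bigl|\frac\omega{v|k|}-1\Bigr|,
\]
as only boundedly many $j$ contribute. By Proposition \ref{prop:main},
\begin{equation}\label{eq:swap}
(1+LH)^{1/2}\bigl(\hh(\psi_L)-\chi(LH)\hh\bigr)\quad\text{is negligible}.
\end{equation}
Hence, along $L_i$,
\[
\int L\omega\,\chi(L\omega)^2d\sigma_\iota\to D\int\psi^2=\frac K{2\pi^2}\int_0^\infty\chi^2.
\]
Use a countable dense family of functions $\chi$. It follows that the image of $\sigma_\iota$ under $L\omega$ converges vaguely to $\frac K{2\pi^2}\frac{d\omega}\omega$ along $L_i$. Since $L_{i+1}/L_i\to1$, it converges along all $L$.

By \eqref{eq:beta}, the rescaled measures concentrate on the two rays in the statement. The rays get equal mass, since $\hh$ is real and so $\sigma_\iota$ is invariant under conjugation.
\end{proof}

In particular, the masses $\sigma_\iota(r\le\omega\le2r)$ are bounded in $r$. Moreover, $|1-X_x|+|1-X_y|\le C\omega$ outside the set $\{\beta=1\}$, which has finite mass. Suppose that functions $Q_L$ satisfy
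\begin{equation}\label{eq:Qbound}
|Q_L|\le C\min\Bigl(1,\ L|1-X_x|+L|1-X_y|,\ \frac1{L\min(\omega,1)}\Bigr).
\end{equation}
Summing over dyadic ranges of $\omega$, we get
\begin{equation}\label{eq:tails}
\lim_{\varepsilon\to0}\limsup_{L\to\infty}\int_{L\omega\notin[\varepsilon,1/\varepsilon]}|Q_L|\,d\sigma_\iota=0.
\end{equation}

\subsection{Variance}

Let $P_0,\dots,P_L$ be a northwest path. Let $\eta^0,\dots,\eta^L$ be the stationary chain which makes a step $\mathcal P_x$ for each west step and $\mathcal P_y$ for each north step. For a functional of this chain, $\E_\iota$ means that we first condition on $\eta^0$. By (A), the edges crossed by the path under $\mu_\iota$ have the same law as the edges $e_0$ of the chain under $\E_\iota$.

Let $c_i$ be real numbers with zero sum. Put $Q=\sum_{i,j}c_ic_j\Re(X_x^{a_{ij}}X_y^{b_{ij}})$, where $a_{ij}$ and $b_{ij}$ count the west and north steps between $P_i$ and $P_j$. By \eqref{eq:edge}, $\sum c_i\bar h(P_i)$ is represented by $\sum c_i\hh(\eta^i)$, up to an error vanishing in $L^2$.

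The part of this sum coming from $\omega\le\varepsilon$ has second moment $\int_{\omega\le\varepsilon}Q\,d\sigma_N$, which is small by \eqref{eq:IR}. The rest can be computed in $L^2(\boldsymbol\pi)$. So for every bounded continuous real $\chi$ vanishing near $0$,
\begin{equation}\label{eq:varformula}
\E_\iota\Bigl|\sum_ic_i\bar h(P_i)-\sum_ic_i\,(\chi(H)\hh)(\eta^i)\Bigr|^2=\int(1-\chi(\omega))^2Q\,d\sigma_\iota.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:liquid}\,{\rm(i), (ii)}]
By \eqref{eq:varformula}, $\Var h(-a,b)=2\int(1-\Re X_x^aX_y^b)\,d\sigma_\iota$ for $a,b\ge0$. Let $P$ and $P'$ tend to infinity in this quadrant, with $|P|\asymp|P'|\asymp L$. The difference of the two integrands satisfies \eqref{eq:Qbound}. Proposition \ref{prop:scaling}, \eqref{eq:tails}, and Frullani's integral give
\begin{equation}\label{eq:vardiff}
\Var h(P)-\Var h(P')=\frac K{\pi^2}\log\frac{|\mathbf z(P)|}{|\mathbf z(P')|}+o(1).
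\end{equation}
Summing over dyadic scales proves (ii). The upper bound in (i) follows by joining $0$ to $P$ along a row and a column.

For the lower bound fix $P\ne0$. The second derivative of $\log|\mathbf z|$ in the direction $P$ at a point $P_*$ is $-\Re(\mathbf z(P)/\mathbf z(P_*))^2$. Since $\mathbf z$ is invertible, this is nonzero for some $P_*\in\Z^2$ in the open northwest quadrant. Take a smooth probability density $\phi$ supported near the origin, and put
\[
W_L=L^{-1}\sum_{P'\in\Z^2}\phi(P'/L)\bigl(\bar h(P'+P)-\bar h(P')\bigr).
\]
By summation by parts and \eqref{eq:vardiff}, the covariance of $W_L$ and its translate by $LP_*$ tends to $\frac K{2\pi^2}$ times an average of that second derivative near $P_*$. So $\Var W_L\ge c$ for large $L$, if the support of $\phi$ is small.

Let $\mathfrak m$ be the spectral measure on $[-\pi,\pi]^2$ of the stationary field $\bar h(\cdot+P)-\bar h(\cdot)$. Then $\Var W_L\le C\int L^2(1+L|p|)^{-4}\,\mathfrak m(dp)$. Summing over dyadic $L\le n$ gives $\int\min(n,|p|^{-1})^2\,\mathfrak m(dp)\ge c\log n$. On the other hand,
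\[
\frac1n\sum_{j=1}^n\Var h(jP)=\int\frac1n\sum_{j=1}^n\frac{\sin^2(jp\cdot P/2)}{\sin^2(p\cdot P/2)}\,\mathfrak m(dp)\ge c\int\min(n,|p|^{-1})^2\,\mathfrak m(dp).\qedhere
\]
\end{proof}

\subsection{Action on exponentials}

For $\psi\in\mathcal S_0$ and $a,b\ge0$ define
\[
\|\psi\|_*^2=\frac K{4\pi^2}\int|\hat\psi(k)|^2\frac{dk}{|k|},\qquad
\mathcal W_L(\psi)=e^{\ii\hh(\psi_L)+\frac12\|\psi\|_*^2},\qquad
\widehat{\psi^{a,b}}(k)=e^{-(a\zeta_x+b\zeta_y)[k]}\hat\psi(k).
\]

\begin{proposition}\label{prop:exp}
The family $\mathcal P_x^{\lfloor aL\rfloor}\mathcal P_y^{\lfloor bL\rfloor}\mathcal W_L(\psi)-\mathcal W_L(\psi^{a,b})$ is negligible. For a large constant $C_0$, so is the spectral projection of $\mathcal W_L(\psi)$ on $\{|1-X_x|+|1-X_y|>C_0\omega\}$.
\end{proposition}

\begin{proof}
We work at finite $N$, and omit errors which vanish as $N\to\infty$.

\emph{Step 1: the generator.} Let $W=e^{\ii\hh(\psi_L)}$. Since $\sum\psi_L=0$, we have $A_jW=We^{\ii\psi_L(j)}A_j$. Thus
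\[
HW=W\sum_j\bigl((1-e^{\ii\psi_L(j)})r_j^++(1-e^{-\ii\psi_L(j)})r_j^-\bigr).
\]
Expand the exponentials to second order. The remainder has norm $O(L^{-2})$. The Fourier transform of $\psi_L^2$ is $O(1/L)$ and is supported in $|k|\le C/L$. So $\|\sum_j\psi_L(j)^2(r_j^\pm-D_N)\|\le CL^{-5/3}$, by \eqref{eq:rates} and \eqref{eq:alpha}. We obtain, in norm,
\begin{equation}\label{eq:HW}
LHW=W\Bigl(\ii LH\hh(\psi_L)+D\int\psi^2\Bigr)+O(L^{-2/3}).
\end{equation}
In the same way,
\begin{equation}\label{eq:alphaW}
\|\alpha W\|=\Bigl\|\sum_j(e^{\ii\psi_L(j)}-1)r_j^+\Bigr\|\le CL^{-2/3}.
\end{equation}

Multiplication by $W$ or $\bar W$ is bounded in the norm $\|(1+LH)^{1/2}\cdot\|$, uniformly in $L$. To see this, apply the inequality $|e^{\ii t}F'-F|^2\le2|F'-F|^2+2t^2|FF'|$ to each hop in the Dirichlet form. Then use $\|A_j\|\le C$ and $\sum\psi_L^2\le C/L$. By duality, this multiplication is also bounded in the norm $\|(1+LH)^{-1/2}\cdot\|$.

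\emph{Step 2: the semigroup.} Let $\widehat{\psi^s}=e^{-sv|k|}\hat\psi$ and $V_s=\mathcal W_L(\psi^s)$. By \eqref{eq:DvK}, $\partial_s\frac12\|\psi^s\|_*^2=-D\int(\psi^s)^2$. So \eqref{eq:HW} gives
\[
(\partial_s+LH)V_s=\ii V_s\cdot\bigl(L(\omega-v|k|)\widehat{\psi^s}(Lk)\,\hh\bigr)+O(L^{-2/3}).
\]
By Step 1, the square of $\|(1+LH)^{-1/2}(\partial_s+LH)V_s\|$ is at most
\[
\varepsilon_L^2=C\int_{c/L\le|k|\le C/L}\Bigl|\frac\omega{v|k|}-1\Bigr|\,d\sigma_N+CL^{-4/3}.
\]
For $w_s=e^{-sLH}V_0-V_s$ it follows that
\[
\tfrac12\partial_s\|w_s\|^2\le-\langle w_s,LHw_s\rangle+\varepsilon_L\|(1+LH)^{1/2}w_s\|\le\|w_s\|^2+\varepsilon_L^2.
\]
By Gronwall's inequality and Proposition \ref{prop:main}, the family $e^{-sLH}\mathcal W_L(\psi)-\mathcal W_L(\psi^s)$ is negligible.

\emph{Step 3: the transfer matrices.} By \eqref{eq:alphaW}, the projection of $W$ on $\{|\alpha|>L^{-3/5}\}$ has norm $O(L^{-1/15})$. With \eqref{eq:low}, this proves the second claim. Let $z=a\zeta_x+b\zeta_y$ and $s=\Re z/v$. On $\{|\alpha|\le L^{-3/5}\}$, \eqref{eq:low} gives
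\[
X_x^{\lfloor aL\rfloor}X_y^{\lfloor bL\rfloor}=e^{-\ii k\lfloor L\Im z\rfloor}e^{-sL\omega}+O(L^{-1/5}).
\]
The first factor acts as a translation. It maps $\mathcal W_L(\psi^s)$ to $\mathcal W_L(\psi^{a,b})$, with a rounding error of norm $O(1/L)$. Step 2 completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:liquid}\,(iii)}

Choose a sequence of functions $\chi\in C_c^\infty(0,\infty)$ with values in $[0,1]$, equal to $1$ on intervals exhausting $(0,\infty)$. Let $\mathcal D\subset\mathcal S_0$ be a countable vector space over $\mathbb Q$ which contains the functions with Fourier transforms $\chi(v|k|)$ and is closed under $\psi\mapsto\psi^{a,b}$ for rational $a,b\ge0$. Proposition \ref{prop:exp} has two consequences for $\psi\in\mathcal D$. Both hold almost surely as $L\to\infty$ along $L_i$.

The first is
\begin{equation}\label{eq:meanW}
\E_\iota\mathcal W_L(\psi)\to1.
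\end{equation}
Indeed, $\E_\iota\mathcal W_L(\psi)-\E_\iota\mathcal W_L(\psi^{a,0})\to0$ for every rational $a$. By Proposition \ref{prop:main}, the projection of $\hh(\psi_L^{a,0})$ on $\{L\omega<c\}$ is negligible, where $c$ depends only on the support of $\hat\psi$. So \eqref{eq:condsum} gives $\limsup\|\hh(\psi_L^{a,0})\|_\iota^2\le C\int(\psi^{a,0})^2$. Now let $a\to\infty$, and use $\Re\zeta_x>0$.

The second allows us to perturb the exponents. For small rational $\varepsilon>0$ and integers $0\le a',b'\le\varepsilon L$,
\begin{equation}\label{eq:perturb}
\limsup\|(\mathcal P_x^{a'}\mathcal P_y^{b'}-1)\mathcal W_L(\psi)\|_\iota^2\le C\varepsilon,
\end{equation}
where $C$ depends only on bounds for $\|\psi\|_*$ and for the support of $\hat\psi$. Indeed, off the exceptional set in Proposition \ref{prop:exp},
\[
|X_x^{a'}X_y^{b'}-1|^2\le C\min(1,\varepsilon L\omega)\le C\bigl(1-|X_x|^{2\lfloor\varepsilon L\rfloor}\bigr).
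\]
The contribution of the right-hand side is $C(\|\mathcal W_L(\psi)\|_\iota^2-\|\mathcal P_x^{\lfloor\varepsilon L\rfloor}\mathcal W_L(\psi)\|_\iota^2)$. It tends to $C(e^{\|\psi\|_*^2}-e^{\|\psi^{\varepsilon,0}\|_*^2})=O(\varepsilon)$.

Now let $L$ be arbitrary, and let $L'$ be the nearest $L_i$. The variable in (iii) is $\sum c_i\bar h(P_i)$ with $c_i=\int_{i/L}^{(i+1)/L}f$, $0\le i<L$. By \eqref{eq:beta}, the corresponding function $Q$ satisfies \eqref{eq:Qbound}. We make three approximations in the norm $\|\cdot\|_\iota$.

First, by \eqref{eq:varformula} and \eqref{eq:tails}, we may replace $\bar h(P_i)$ by $(\chi(L'H)\hh)(\eta^i)$. The error is asymptotically small if $\chi$ is far enough in our sequence.

Next, by Proposition \ref{prop:scaling}, the covariance of these new variables at times $\lfloor L\tau\rfloor\le\lfloor L\tau'\rfloor$ converges uniformly to
\[
\mathcal K(\tau,\tau')=\frac K{2\pi^2}\int_0^\infty\chi(vk)^2\,\Re e^{-k\,\mathbf z(\gamma(\tau')-\gamma(\tau))}\,\frac{dk}k.
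\]
We extend $\mathcal K$ symmetrically. It is continuous, so with a small error we may replace $f\,d\tau$ by a finite sum $\sum_lf_l\delta_{\tau_l}$ with rational $f_l$.

Finally, by \eqref{eq:swap}, we may replace $\chi(L'H)\hh$ by $\hh(\psi_{L'})$, where $\hat\psi=\chi(v|k|)$.

By the Markov property, the characteristic function of the resulting variable at $1$ is
\[
e^{-\frac12\sum_lf_l^2\|\psi\|_*^2}\;\E_\iota\Bigl[\mathcal W_{L'}(f_1\psi)\,\mathcal P_x^{a_1}\mathcal P_y^{b_1}\bigl(\mathcal W_{L'}(f_2\psi)\,\mathcal P_x^{a_2}\mathcal P_y^{b_2}(\cdots)\bigr)\Bigr],
\]
where $(-a_l,b_l)/L'\to\gamma(\tau_{l+1})-\gamma(\tau_l)$. We evaluate it from the inside, using Proposition \ref{prop:exp}, the identity $\mathcal W(\psi)\mathcal W(\psi')=e^{-\langle\psi,\psi'\rangle_*}\mathcal W(\psi+\psi')$, and finally \eqref{eq:meanW}. At each step the limits of $a_l/L'$ and $b_l/L'$ may be replaced by nearby rationals, with an arbitrarily small error, by \eqref{eq:perturb}. The limit is $\exp(-\frac12\sum_{l,l'}f_lf_{l'}\mathcal K(\tau_l,\tau_{l'}))$.

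As the approximations are refined, the double sum tends to \eqref{eq:gff}, by Frullani's integral and $\int f=0$. Applying this to all multiples of $f$ completes the proof. \qed

\section{Current}\label{sec:current}

\subsection{Two rows with different parameters}

Fix a set $B\in\II$ of positive measure on which the constant in the upper bound of Theorem \ref{thm:liquid}(i) is bounded. For small $\varepsilon\ge0$, put $y'=x/(u+\varepsilon)$. In this section every diagram carries the law $F\mapsto\E[\mathcal P_F1\mid B]$.

Consider a strip of two rows, with rapidity $y$ in the lower row, $y'$ in the upper row, and $x$ in the columns. As in Proposition \ref{prop:pure}, the laws of its finite pieces are consistent. They define a measure $\nu_\varepsilon$ which is invariant under horizontal translations. The measure $\nu_0$ is the two-row marginal of the average of $\mu_\iota$ over $B$. The law of the vertical edges below the strip does not depend on $\varepsilon$.

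\begin{lemma}\label{lem:cont}
As $\varepsilon\to0$, the measures $\nu_\varepsilon$ converge locally to $\nu_0$.
\end{lemma}

\begin{proof}
Fix a finite set of columns. Compare the two rectangles whose rows have rapidities $(y,y',y)$ and $(y,y,y')$, from the bottom up. Their lower two rows have laws $\nu_\varepsilon$ and $\nu_0$. Their data, in the sense of Section \ref{sub:diagrams}, have the same law.

By Lemma \ref{lem:heavy}(b), with probability close to one we can cut at sites with at least $M$ particles within distance $R$ on both sides. Given the data, the two Boltzmann measures between the cuts then live on the same set. Their weights differ by factors $1+O_R(\varepsilon)$. By property (B), it remains to let $\varepsilon\to0$, then $R\to\infty$, and then $M\to\infty$.
\end{proof}

Call a face of the strip \emph{low} if its lower edge is occupied and its upper edge is empty, and \emph{high} in the opposite case.

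\begin{lemma}\label{lem:runs}
Uniformly in small $\varepsilon\ge0$, the $\nu_\varepsilon$-probability that $n+1$ given consecutive faces are all low, or all high, is $O(n^{-3/2})$.
\end{lemma}

\begin{proof}
Suppose that the faces are all low. Each of the $n$ columns between them is then either empty or fully occupied. Record this as a word in $0$ and $1$. The word can be read from the edges below the strip.

At every occurrence of $01$ we can lower the height of the face between the two columns. These changes are independent of one another and keep the boundary fixed. Each multiplies the weight by at least $c$. By the Gibbs property, words with at least $n^{1/10}$ such occurrences contribute at most $(1+c)^{-n^{1/10}}$.

Divide the word into $\lceil5n^{1/10}\rceil$ nearly equal pieces. If there are fewer than $n^{1/10}$ occurrences of $01$, then one of the pieces is constant. Since $0<\sss<1$, Chebyshev's inequality and Theorem \ref{thm:liquid}(i) bound the probability of this by $Cn^{1/10}\cdot n^{-9/5}\log n$. For high faces use $10$ in place of $01$.
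\end{proof}

\subsection{Computing the current}

\begin{proof}[Proof of \eqref{eq:current}]
Both $V^\uparrow$ and $V^\downarrow$ are bounded by a constant times the length of the run of low or high faces ending at the given face. So they are integrable by Lemma \ref{lem:runs}.

Insert a crossing of the two rows at one face of the strip. On its right the rows have rapidities $(y,y')$, and on its left $(y',y)$. This is again a diagram, and the crossing has weights $w_{u/(u+\varepsilon)}$. Call the crossing \emph{up} if its two right edges form a low pair and its two left edges form a high pair. Call it \emph{down} in the opposite case, and \emph{idle} otherwise. By (A) and \eqref{eq:density}, applied to its two lower edges,
\begin{equation}\label{eq:updown}
\mathbb P(\text{down})-\mathbb P(\text{up})=\rho(\log y',\theta)-\rho(\log y,\theta).
\end{equation}

We use the bijectivisation of the Yang--Baxter equation \cite[Sections 3.2 and 3.6, Lemma 4.3]{NP}. It moves the crossing one column to the right by a local random update, and it transports Boltzmann measures with any fixed boundary edges. So it maps the law of our diagram to that of the shifted one. The update has the following rules:
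\begin{itemize}
\item An idle crossing becomes up (or down) at an up (or down) seed, with probability $\varepsilon\cdot\text{rate}+O(\varepsilon^2)$. Otherwise it stays idle.
\item An up (or down) crossing keeps its state if the next face is low (or high). Otherwise it becomes idle.
\end{itemize}

Start the crossing $R$ faces to the left of a given face, and move it to that face. The configuration through which it passes has law $\nu_\varepsilon$. If it ends in the up state, then it either became up at a seed followed by a run of low faces, or was up all the way. The second possibility has probability $O(R^{-3/2})$.

Letting $R\to\infty$ and using Lemma \ref{lem:runs}, we first see that at any face the crossing is idle with probability $1-O(\varepsilon)$. Now decompose $\varepsilon^{-1}\mathbb P(\text{up})$ according to the distance $j$ to the seed. The terms are $O((1+j)^{-3/2})$, uniformly in $\varepsilon$. By Lemma \ref{lem:cont}, each tends to the mean under $\nu_0$ of the corresponding term of $V^\uparrow$. So $\varepsilon^{-1}\mathbb P(\text{up})\to\nu_0(V^\uparrow)$, and likewise for down jumps.

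Dividing \eqref{eq:updown} by $\varepsilon$, we find
\[
\E\bigl[\mu_\iota(V^\downarrow-V^\uparrow)\bigm|B\bigr]=\partial_u\,\rho(\xi-\log u,\theta)=-u^{-1}\rho_\xi(\xi+\lambda,\theta).
\]
Since $B$ was arbitrary, \eqref{eq:current} holds for almost every $\mu_\iota$.
\end{proof}

\subsection{Sign of the Hessian}

The functions $\sss$, $\ttt$ and $J$ all solve \eqref{eq:pde}. Borodin and Toninelli \cite{BT} observed that a harmonicity property of this kind leads to a nonpositive Hessian determinant; see also \cite{KP} for conductivity equations associated with surface tensions. To get the strict inequality we use the boundary values.

\begin{proof}[End of the proof of Theorem \ref{thm:current}]
Analyticity follows from Proposition \ref{prop:param}. Fix a point of $\mathfrak L$, and choose $a,b,d$ so that
\[
w=-uJ+a\sss+b\ttt-d=\rho_\xi(\xi+\lambda,\theta)+a\rho(\xi,\theta)+b\rho(\xi+\lambda,\theta)-d
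\]
vanishes at this point together with its gradient. The boundary function $w_0$ is constant to the left of $-\lambda$ and has two pieces to the right. So Lemma \ref{lem:sectors} applies with $r\le2$, and the zero has order exactly two.

Thus the Hessian of $w$ in the variables $(\xi,\theta)$ is nonzero. By \eqref{eq:pde} its trace is zero, so its determinant is negative. At a critical point, the sign of this determinant does not depend on the coordinates. In the coordinates $(\sss,\ttt)$ the Hessian of $w$ is $-u\operatorname{Hess}J$. Hence $\det\operatorname{Hess}J<0$.
\end{proof}

\begin{thebibliography}{KKMST09}\small

\bibitem[Agg18]{Agg18} A. Aggarwal, \emph{Current fluctuations of the stationary ASEP and six-vertex model}, Duke Math. J. 167 (2018), 269--384.

\bibitem[Agg22]{Agg22} A. Aggarwal, \emph{Nonexistence and uniqueness for pure states of ferroelectric six-vertex models}, Proc. London Math. Soc. 124 (2022). arXiv:2004.13272.

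\bibitem[Ale87]{Ale} G. Alessandrini, \emph{Critical points of solutions of elliptic equations in two variables}, Ann. Scuola Norm. Sup. Pisa 14 (1987).

\bibitem[ADH+26]{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers, and I. Manolescu, \emph{Conformal invariance of the six-vertex model's height function}, arXiv:2610.07454.

\bibitem[Bax78]{Bax} R. J. Baxter, \emph{Solvable eight-vertex model on an arbitrary planar lattice}, Phil. Trans. Roy. Soc. London A 289 (1978).

\bibitem[BIK98]{BIK} N. M. Bogoliubov, A. G. Izergin, and N. A. Kitanine, \emph{Correlation functions for a strongly correlated boson system}, Nuclear Phys. B 516 (1998).

\bibitem[BB15]{BB} A. Borodin and A. Bufetov, \emph{An irreversible local Markov chain that preserves the six vertex model on a torus}, arXiv:1509.05070.

\bibitem[BBW16]{BBW} A. Borodin, A. Bufetov, and M. Wheeler, \emph{Between the stochastic six vertex model and Hall--Littlewood processes}, arXiv:1611.09486.

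\bibitem[BF14]{BF} A. Borodin and P. L. Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. 325 (2014). arXiv:0804.3035.

\bibitem[BT18]{BT} A. Borodin and F. Toninelli, \emph{Two-dimensional anisotropic KPZ growth and limit shapes}, J. Stat. Mech. (2018). arXiv:1806.10467.

\bibitem[BO26]{BO} A. Bufetov and E. Obukhov, \emph{The limit shape of uniform alternating sign matrices}, arXiv:2612.02173.

\bibitem[BS95]{BS} D. J. Bukman and J. D. Shore, \emph{The conical point in the ferroelectric six-vertex model}, J. Stat. Phys. 78 (1995).

\bibitem[CFT19]{CFT} S. Chhita, P. L. Ferrari, and F. Toninelli, \emph{Speed and fluctuations for some driven dimer models}, Ann. Inst. Henri Poincar\'e D 6 (2019).

\bibitem[vD06]{vD} J. F. van Diejen, \emph{Diagonalization of an integrable discretization of the repulsive delta Bose gas on the circle}, Comm. Math. Phys. 267 (2006). arXiv:math-ph/0604029.

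\bibitem[DKLM26]{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, and I. Manolescu, \emph{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, arXiv:2603.06268.

\bibitem[dGKW21]{dGKW} J. de Gier, R. Kenyon, and S. S. Watson, \emph{Limit shapes for the asymmetric five vertex model}, Comm. Math. Phys. 385 (2021), 793--836.

\bibitem[GMT20]{GMT} A. Giuliani, V. Mastropietro, and F. Toninelli, \emph{Non-integrable dimers: universal fluctuations of tilted height profiles}, Comm. Math. Phys. 377 (2020).

\bibitem[KOS06]{KOS} R. Kenyon, A. Okounkov, and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).

\bibitem[KP22]{KP} R. Kenyon and I. Prause, \emph{Gradient variational problems in $\mathbb R^2$}, Duke Math. J. 171 (2022).

\bibitem[KKMST09]{KKMST} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov, and V. Terras, \emph{On the thermodynamic limit of form factors in the massless XXZ Heisenberg chain}, J. Math. Phys. 50 (2009).

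\bibitem[Kor13]{Kor} C. Korff, \emph{Cylindric versions of specialised Macdonald functions and a deformed Verlinde algebra}, Comm. Math. Phys. 318 (2013). arXiv:1110.6356.

\bibitem[Loe75]{Loeb} P. A. Loeb, \emph{Conversion from nonstandard to standard measure spaces and applications in probability theory}, Trans. Amer. Math. Soc. 211 (1975).

\bibitem[MV74]{MV} H. L. Montgomery and R. C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) 8 (1974).

\bibitem[NP22]{NP} M. Nicoletti and L. Petrov, \emph{Irreversible Markov dynamics and hydrodynamics for KPZ states in the stochastic six vertex model}, arXiv:2201.12497.

\bibitem[NK96]{NK} J. D. Noh and D. Kim, \emph{Finite-size scaling and the toroidal partition function of the critical asymmetric six-vertex model}, Phys. Rev. E 53 (1996).

\bibitem[Ope26]{OAI} OpenAI, \emph{The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$}, preprint (2026), \texttt{github.com/openai/math}.

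\bibitem[PS91]{PS} L. Pitaevskii and S. Stringari, \emph{Uncertainty principle, quantum fluctuations, and broken symmetries}, J. Low Temp. Phys. 85 (1991).

\bibitem[Sla89]{Sla} N. A. Slavnov, \emph{Calculation of scalar products of wave functions and form factors in the framework of the algebraic Bethe ansatz}, Theoret. and Math. Phys. 79 (1989).

\bibitem[Ton17]{Ton} F. Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, Ann. Probab. 45 (2017). arXiv:1503.05339.

\bibitem[Tsi06]{Tsi} N. V. Tsilevich, \emph{Quantum inverse scattering method for the $q$-boson model and symmetric functions}, Funct. Anal. Appl. 40 (2006).

\bibitem[YY69]{YY} C. N. Yang and C. P. Yang, \emph{Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction}, J. Math. Phys. 10 (1969).

\end{thebibliography}
\end{document}
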